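\documentclass[a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{\mathrm{X}}
\newcommand{\Kern}{\mathcal{K}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}

\newtheorem{thm}{Theorem}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\begin{document}
\title[$L^p$ multipliers for Grushin operators]{Sharp $L^p$ multiplier theorems for Grushin operators and the failure of the Euclidean exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A theorem of A.\ Martini and D.\ M\"uller identifies $(d_1+d_2)/2$ as the order of smoothness that makes a spectral multiplier of the Grushin operator
\[L=-\Delta_x-|x|^2\Delta_y\]
on $\R^{d_1}_x\times\R^{d_2}_y$ bounded on all $L^p$ spaces, $1<p<\infty$. We study the order needed for a given $p$. We determine it for every $p$ when $d_1=d_2=1$, for $p\le 2(d_1+1)/(d_1+3)$ in arbitrary dimensions, and in larger ranges when $d_1\le2$. We also show that the Euclidean Bochner-Riesz exponent is incorrect, on an interval of values of $p$, for every pair $(d_1,d_2)$. In the plane, the Bochner-Riesz means of all positive orders are bounded on $L^p$ if and only if $8/5\le p\le 8/3$.
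\end{abstract}

\maketitle

\section{Introduction}

Consider the Grushin operator
\[L=-\Delta_x-|x|^2\Delta_y\]
on $\X=\R^{d_1}_x\times\R^{d_2}_y$, and put $d=d_1+d_2$. The spectral theorem associates an operator $F(L)$ on $L^2(\X)$ with each bounded Borel function $F$. Fix a nonnegative $\chi\in C_c^\infty(\R)$, supported in $[1/2,2]$, with $\sum_{j\in\Z}\chi(2^{-j}t)=1$ for $t>0$. We measure the smoothness of $F$ by
\[\|F\|_{MW_2^s}=\sup_{t>0}\|\chi\,F(t\,\cdot)\|_{W_2^s},\]
where $W_2^s$ is the $L^2$ Sobolev space of order $s$ on $\R$.

Martini and M\"uller \cite{MM}, completing work of Martini and Sikora \cite{MS}, proved that $F(L)$ is of weak type $(1,1)$ and bounded on $L^p(\X)$, $1<p<\infty$, if this norm is finite for some $s>d/2$. We ask how far $s$ can be lowered once $p$ is fixed. Set
\[\delta=\Bigl|\frac1p-\frac12\Bigr|,\qquad
\sigma(p)=\max\Bigl\{d\delta,\ \ \frac13+\Bigl(\frac{d_1}3+d_2\Bigr)\delta,\ \ \frac12\Bigr\},\]
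and consider the following four situations:
\begin{enumerate}
\item[(A)] $d_1,d_2$ are arbitrary and $\delta\ge1/(d_1+1)$;
\item[(B)] $d_1=1$ and $\delta\ge1/(3d_2-1)$;
\item[(C)] $d_1=2$ and $\delta\ge1/4$;
\item[(D)] $d_1=d_2=1$ and $p$ is arbitrary.
\end{enumerate}

\begin{thm}\label{thm:mult}
Let $1<p<\infty$, and assume one of \textup{(A)--(D)}. If $s>\sigma(p)$, then
\[\|F(L)\|_{L^p\to L^p}\le C_{p,s}\|F\|_{MW_2^s}.\]
\end{thm}

\begin{thm}\label{thm:br}
Let $1\le p\le\infty$, and assume one of \textup{(A)--(D)}. If $\kappa>\sigma(p)-1/2$, then
\[\sup_{t>0}\|(1-tL)_+^\kappa\|_{L^p\to L^p}<\infty.\]
\end{thm}

Neither threshold can be lowered.

\begin{thm}\label{thm:nec}
Let $d_1,d_2\ge1$, $1\le p\le\infty$ and $s,\kappa\ge0$ be arbitrary. The estimate of Theorem~\ref{thm:mult} can hold for all $F$ only if $s\ge\sigma(p)$. That of Theorem~\ref{thm:br} can hold only if $\kappa\ge\sigma(p)-1/2$.
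\end{thm}

To our knowledge, the best earlier result is due to Niedorf \cite{N}. Improving on Chen and Ouhabaz \cite{CO}, he obtained the conclusions of Theorems~\ref{thm:mult} and~\ref{thm:br} for
\[\delta\ge\max\{1/d_1,\,1/(d_2+1)\}.\]
This range contains no $p\in(1,\infty)$ when $d_1\le2$ or $d_2=1$. Case (A) weakens the first constraint and removes the second. On Heisenberg groups, the obstacle posed by a one-dimensional second layer was recently overcome by M\"uller, Niedorf, Seeger and Stovall \cite{MNSS}, by means of square functions for the wave equation.

The necessity of $s\ge d\delta$ is known in great generality \cite{MMN}, and the corresponding Euclidean index has been regarded as the conjectural one for the Bochner-Riesz means of $L$ (see, e.g., \cite{MoS}). What is new in Theorem~\ref{thm:nec} is the middle term of $\sigma(p)$. It exceeds the other two when
\[\frac1{2d_1+6d_2}<\delta<\frac1{2d_1},\]
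so the Euclidean form of the Bochner-Riesz conjecture is false for every pair $(d_1,d_2)$. An analogous phenomenon for Hermite expansions was discovered by Lee and Ryu \cite{LR}. For $d_1=2$ we find that $d\delta$ is the correct threshold exactly when $\delta\ge1/4$. In the plane the threshold is $\max\{1/2,(1+4\delta)/3\}$ for all $p$. We do not claim that $\sigma(p)$ is the threshold outside (A)--(D), and we do not treat the endpoint $s=\sigma(p)$.

\section{Structure of the proof}

Theorems~\ref{thm:mult} and~\ref{thm:br} will be deduced in Section~\ref{s:final} from an estimate for compactly supported multipliers.

\begin{prp}\label{prp:main}
Assume one of \textup{(A)--(D)}, and let $s>\sigma(p)$. If $F$ is supported in a compact interval $J\subseteq(0,\infty)$, then $\|F(L)\|_{p\to p}\le C_{J,p,s}\|F\|_{W_2^s}$.
\end{prp}

Let $\varrho$ be the control distance of $L$. The ball $B((a,0),R)$ is contained in the set where $|x-a|\le R$ and $|y|\lesssim R\max\{R,|a|\}$, and its measure is comparable to $R^d\max\{R,|a|\}^{d_2}$ \cite[Proposition 3]{MS}. Write $D=-i\partial$. The Fourier transform in $y$, denoted by $f\mapsto f^\eta$, turns $L$ into the Hermite operator $H_\mu=-\Delta_x+\mu^2|x|^2$ with $\mu=|\eta|$. Hence
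\[K=L/|D_y|\]
has spectrum $2\N+d_1$. For dyadic $M\ge1$ put
\[G_M=F(L)\chi(K/M),\qquad G_M^+=\sum_{M'\ge M}G_{M'}.\]
Functions in the range of either operator have $y$-frequencies $|\eta|\lesssim1/M$, and $|\eta|\sim1/M$ in the case of $G_M$.

We use two results from \cite{MM}, namely Proposition 3 and Lemma 11. For smooth $F$ supported in $J$, $m\in\N$, $z=(x,y)$ and $w=(a,b)$, they give the kernel bounds
\begin{gather}
\int(1+\varrho(z,w))^m|\Kern_{F(L)}(z,w)|\,dz\lesssim\|F\|_{W_2^s}\qquad(s>m+d/2),\label{eq:MM1}\\
\int|y-b|^{2m}|\Kern_{G_M}(z,w)|^2\,dz\lesssim M^{2m-d_2}\bigl(\one_{|a|\le C_mM}+e^{-|a|}\bigr)\|F\|_{W_2^m}^2.\label{eq:MM2}
\end{gather}
Proposition~\ref{prp:main} holds for $\delta=1/2$ by \eqref{eq:MM1}, and for $\delta=0$ by Sobolev's embedding. By interpolation, it is enough to treat $\delta=1/4$ in case (C) and $\delta=1/8$ in case (D). By duality we may assume $1<p<2$. The conjugate exponent is denoted by $q$.

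Fix a small $\eps>0$, and let $R$ be a large dyadic number. We write $U\lessapprox V$ for $U\le C_\eps R^{C\eps}V$, with $C$ independent of $\eps$. A quantity is \emph{negligible} if it is $O(R^{-m})$ for every $m$. By a Littlewood-Paley decomposition of $F$, followed by a cutoff to a slightly larger $J$, it suffices to prove $\|F(L)\|_{p\to p}\lessapprox R^{\sigma(p)}$ when
\begin{equation}\label{eq:adm}
\supp F\subseteq J,\qquad\|F\|_{W_2^m}\le C_mR^{(1-\eps)m}\quad\text{for all }m\in\N.
\end{equation}
We assume \eqref{eq:adm} until Section~\ref{s:final}. Then $\int_{|t|\ge cR}|\hat F|$ is negligible for each fixed $c>0$. Moreover, if $I$ runs over a partition of $\R$ into intervals of length $1/S$, with $1\le S\le R$, then
\begin{equation}\label{eq:disc}
\sum_I\sup_I|F|^2\lesssim S\|F\|_2^2+\|F\|_2\|F'\|_2\lesssim R.
\end{equation}
Discrete norms of this kind go back to \cite{CS}.

Let $1\ll A_0\ll A$ be constants depending on $J$. A pair $(G,Q)$ is called
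\begin{itemize}
\item a \emph{near piece} if $G=G_M$ with $M<R$, or $G=G_M^+$ with $M=R$, and
\[Q=\{|x|\le A\max\{M,R^\eps\},\ |y|\le AMR\};\]
\item a \emph{far piece} if $G=G_M^+$ with $M\ge R$, and $Q=B((a,0),3R)$ with $A_0M\le|a|<2A_0M$.
\end{itemize}
The following localization is in the spirit of \cite{N}.

\begin{lem}\label{lem:loc}
We have $\|F(L)\|_{p\to p}\lessapprox1+\sup\|\one_QG\one_Q\|_{p\to p}$, the supremum being taken over all pieces.
\end{lem}
\begin{proof}
By \eqref{eq:MM1}, \eqref{eq:adm} and Schur's test, the part of the kernel where $\varrho\ge R$ is negligible. By doubling and translation invariance in $y$, it remains to estimate $\one_BF(L)\one_B$ for $B=B((a_0,0),3R)$.

If $|a_0|\ge A_0R$, choose $M$ with $A_0M\le|a_0|<2A_0M$. For $M'<M$, \eqref{eq:MM2} gives $\|G_{M'}\one_B\|_{1\to2}\lesssim e^{-|a_0|/4}$, whereas $|B|\lesssim|a_0|^{2d}$. These terms can be discarded, and a far piece is left.

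If $|a_0|<A_0R$, write $F(L)=\sum_{M<R}G_M+G_R^+$. The last term is controlled by a near piece. For each of the $O(\log R)$ others, tile $\R^{d_2}$ by cubes of side $MR$. Remove from the kernel of $\one_BG_M\one_B$ the part where $\max\{|x|,|a|\}>A\max\{M,R^\eps\}$, or where $y$ and $b$ lie in cubes that do not touch. By \eqref{eq:MM2}, applied to $F$ and $\bar F$, this part has negligible Hilbert-Schmidt norm, and norm $O(|B|^{1/2})$ on $L^1$. It is therefore negligible on $L^p$. The rest is a sum, with bounded overlap, of restrictions of translates of $\one_QG_M\one_Q$.
\end{proof}

Our task is thus to show, for every piece, that
\begin{equation}\label{eq:goal}
\|\one_QG\one_Q\|_{p\to p}\lessapprox R^{\sigma(p)}.
\end{equation}
Since \eqref{eq:adm} is stable under conjugation, we may equally prove this with $q$ in place of $p$. From now on $S=\min\{M,R\}$. As in the argument of Fefferman and Stein \cite{F}, H\"older's inequality gives
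\begin{equation}\label{eq:holder}
\|\one_QG\one_Q\|_{p\to p}\le|Q|^\delta\|G\one_Q\|_{p\to2},\qquad|Q|\lessapprox S^{d_1}(MR)^{d_2}.
\end{equation}
Interpolating $\|G_M\|_{1\to2}\lesssim1$ with $\|G_M\|_{2\to2}\lesssim R^{1/2}$, we see that pieces with $M<R^\eps$ have norm $\lessapprox R^{1/2+(d_2-1)\delta}$. This is sufficient in cases (A), (C) and (D), \emph{where we may therefore assume $M\ge R^\eps$}.

In Section~\ref{s:cluster} we estimate $\|G\one_Q\|_{p\to2}$. Unlike \cite{CO,N}, where separate restriction theorems are applied in $x$ and in $y$, we use a dispersive estimate in both variables at once. It shows that near $x=0$ the dispersion in $y$ sets in at time $M^{2/3}$, which explains the thirds in $\sigma(p)$. This settles (A) and (B). In the other two cases \eqref{eq:holder} is too wasteful. We replace it by a bilinear argument in Section~\ref{s:bil}, and in Section~\ref{s:plane} by local smoothing combined with the periodicity of $e^{i\theta K}$.

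\section{Dispersion and spectral clusters}\label{s:cluster}

\begin{lem}\label{lem:disp}
Let $\zeta\in C_c^\infty(\R^{d_2})$. There is $c>0$, depending on $A$, $J$ and $\zeta$, with the following property. Let $\beta$ range over a bounded set of smooth functions supported in $\{1/2\le|\tau|\le2\}$, and let $\lambda\in J$ and $1\le T\le cM$. Then the kernel of
\[\Pi_T=\int\beta(t/T)\,e^{it(\lambda-L)}\zeta(MD_y)\,dt\]
satisfies, for $|a|\le AM$ and all $x,y,b$,
\[|\Kern_{\Pi_T}((x,y),(a,b))|\lesssim M^{-d_2}T^{-(d_1-1)/2}\Bigl(1+\frac{T(T+|a|)^2}{M^2}\Bigr)^{-d_2/2}.\]
\end{lem}
\begin{proof}
By Mehler's formula, for $0<|t|\mu<\pi/2$ the kernel of $e^{-itH_\mu}$ is
\[\Bigl(\frac\mu{2\pi i\sin2t\mu}\Bigr)^{d_1/2}\exp\Bigl(\frac{i\mu}4\bigl(|x-a|^2\cot t\mu-|x+a|^2\tan t\mu\bigr)\Bigr).\]
Substitute $t=T\tau$, $\eta=\omega/M$, and expand the even functions $v\cot v$ and $v\tan v$. The kernel of $\Pi_T$ becomes $M^{-d_2}T^{1-d_1/2}\mathcal I$, where
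\[\mathcal I=\iint e^{iT\phi(\tau,\omega)+i(y-b)\cdot\omega/M}\,\mathfrak a(\tau,\omega)\,d\tau\,d\omega,\qquad\phi=\lambda\tau+\frac U\tau-Vg(\tau,\omega),\]
\[U=\frac{|x-a|^2}{4T^2},\qquad V=\frac{3|x+a|^2+|x-a|^2}{12M^2}.\]
Here $\mathfrak a$ is bounded in $C_c^\infty$, and $g=\tau|\omega|^2+O(c^2)$ in $C^\infty$. Note that
\[(|a|^2+T^2U)/M^2\lesssim V\lesssim A^2+c^2U.\]
Since $T+|a|\lesssim M$, a bound $|\mathcal I|\lesssim T^{-(d_2+1)/2}$ is always sufficient. If $U$ is large, then $|\partial_\tau\phi|\gtrsim U$, and integration by parts gives this bound. So we may assume $U,V\lesssim1$.

Suppose that $V\le v_0$, where $v_0$ is a small constant. We can again integrate by parts, unless $U\sim1$ and $\tau$ is close to $\tau_0=\pm\sqrt{U/\lambda}$. In that case stationary phase in $\tau$ produces a factor $T^{-1/2}$, an amplitude bounded in $C_c^\infty$, and the critical value
\[\lambda\tau_0+U/\tau_0-V\bigl(g(\tau_0,\omega)+O(V)\bigr),\]
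with the error measured in $C^\infty$. The expression in parentheses has $\omega$-Hessian close to $2\tau_0\,\mathrm{Id}$. Hence $|\mathcal I|\lesssim T^{-1/2}(1+TV)^{-d_2/2}$, which suffices because $V\gtrsim(T+|a|)^2/M^2$.

Suppose that $V>v_0$. We integrate by parts where $|\partial_\tau\phi|\ge\lambda/4$. Where $|\partial_\tau\phi|\le\lambda/2$ we have $U/\tau^2+V|\omega|^2\ge\lambda/3$, so that
\[\det\phi''=2\tau^{-1}(-2V\tau)^{d_2}\bigl(U/\tau^2+V|\omega|^2\bigr)+O(c^2)\]
stays away from zero if $c$ is small in terms of $v_0$. Stationary phase in all the variables gives $|\mathcal I|\lesssim T^{-(d_2+1)/2}$.
\end{proof}

We now run the Stein-Tomas argument, in the form used for spectral clusters \cite{So}.

\begin{prp}\label{prp:cluster}
Let $0\le\rho\le AM$, $E=\{(x,y):\rho\le|x|\le AM\}$, and
\[\Sigma=\sup_{1\le T\le S}T^{1-(d_1+1)\delta}\Bigl(1+\frac{T(T+\rho)^2}{M^2}\Bigr)^{-d_2\delta}.\]
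For every interval $I$ of length $1/S$ that meets $J$, and for $G\in\{G_M,G_M^+\}$,
\begin{align}
\|\one_I(L)\one_{|D_y|\le A/M}\one_E\|_{p\to2}^2&\lessapprox S^{-1}M^{-2d_2\delta}\,\Sigma,\label{eq:cluster}\\
\|G\one_E\|_{p\to2}^2&\lessapprox RS^{-1}M^{-2d_2\delta}\,\Sigma.\label{eq:restr}
\end{align}
\end{prp}
\begin{proof}
Take $\zeta\ge0$ equal to $1$ on $\{|\omega|\le A\}$. Take a Schwartz function $\psi\ge0$ with $\psi\ge1$ on $[-1,1]$ and $\supp\hat\psi\subseteq[-c/2,c/2]$, and let $\lambda\in I\cap J$. The left-hand side of \eqref{eq:cluster} is at most $\|\one_E\Lambda\one_E\|_{p\to q}$, where
\[\Lambda=\psi(S(\lambda-L))\zeta(MD_y)=\frac1{2\pi S}\int\hat\psi(t/S)e^{it(\lambda-L)}\zeta(MD_y)\,dt.\]
Split the integral smoothly into a part with $|t|\lesssim1$ and dyadic parts $\Pi_T$, $1\le T\le cS$. Interpolation between Lemma~\ref{lem:disp} and $\|\Pi_T\|_{2\to2}\lesssim T$ gives $\|\one_E\Pi_T\one_E\|_{p\to q}\lesssim M^{-2d_2\delta}\Sigma$.

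The part with $|t|\lesssim1$ is $g(L)\zeta(MD_y)$, with $g$ in a bounded set of Schwartz functions. The heat kernel of $H_\mu$ is dominated by the Euclidean one. So $(1+H_\mu)^{-d_1}$ maps $L^1$ to $L^2$, and $g(H_\mu)$ maps $L^1$ to $L^\infty$, uniformly in $\mu$. This part thus has norm $O(M^{-d_2})$ from $L^1$ to $L^\infty$ and $O(1)$ on $L^2$, and obeys the same bound. This proves \eqref{eq:cluster}. Orthogonality and \eqref{eq:disc} then give \eqref{eq:restr}.
\end{proof}

For a far piece we can take $\rho=M$, and \eqref{eq:holder} yields
\begin{equation}\label{eq:far}
\|\one_QG\one_Q\|_{p\to p}\lessapprox R^{d\delta}\max\{1,R^{(1-(d+1)\delta)/2}\}.
\end{equation}

\begin{proof}[Proof of \eqref{eq:goal} in case \textup{(A)}]
Here $\Sigma\le1$ and $d_1\delta\ge1/2$. By \eqref{eq:holder} and \eqref{eq:restr}, each piece has norm $\lessapprox S^{d_1\delta-1/2}R^{1/2+d_2\delta}\le R^{d\delta}$.
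\end{proof}

\begin{proof}[Proof of \eqref{eq:goal} in case \textup{(B)}]
Put $\gamma=(1-2\delta)/3$. Then $\sigma(p)=d\delta+\gamma$, and the hypothesis on $\delta$ reads
\begin{equation}\label{eq:B}
1-(d_2+1)\delta\le2\gamma.
\end{equation}
Far pieces are covered by \eqref{eq:far}. For near pieces it is enough to show that
\begin{equation}\label{eq:Bgoal}
\|G\one_Q\|_{p\to2}^2\lessapprox M^{-2d_2\delta}R^{2\gamma}.
\end{equation}
With $\rho=0$, checking $T=1$, $T=M^{2/3}$ and $T=M$ shows that $\Sigma\lesssim M^{2\gamma}$. So \eqref{eq:restr} gives \eqref{eq:Bgoal} when $M=R$.

Let $M<R$. Put $Z=\chi(K/M)^2\zeta(MD_y)$, where $\zeta\in C_c^\infty(\R^{d_2}\setminus\{0\})$ is radial, nonnegative, and equal to $1$ on a large annulus. On the range of $Z$, the spectrum of $L$ lies in a fixed compact interval $J'\subseteq(0,\infty)$. Arguing as above, with intervals of length $1/R$, we have to bound the norm from $L^p(Q)$ to $L^q(Q)$ of
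\[\int\hat\psi(t/R)e^{it(\lambda-L)}Z\,dt\]
by the right-hand side of \eqref{eq:Bgoal}.

The part with $|t|\lesssim MR^\eps$ is $g(\lambda-L)Z$, where $|g(u)|\lessapprox M(1+M|u|)^{-2}$. If $M\ge R^\eps$, it is controlled by summing \eqref{eq:cluster}, with $J'$ in place of $J$. If $M<R^\eps$, we only need that $\one_{J'}(L)$ maps $L^p$ to $L^2$, which follows from \eqref{eq:MM2}.

Let $\Pi$ be the part with $|t|\sim T$, where $MR^\eps\le T\le R$. Let $h_k$ be the $k$-th Hermite function, $h_k^\mu(x)=\mu^{1/4}h_k(\mu^{1/2}x)$ and $[k]=2k+1$. Up to a constant, the kernel of $\Pi$ is
\[\sum_k\chi([k]/M)^2\iint\beta(t/T)\,\zeta(M\eta)\,h_k^{|\eta|}(x)\,h_k^{|\eta|}(a)\,e^{it(\lambda-[k]|\eta|)+i(y-b)\cdot\eta}\,d\eta\,dt,\]
with $\beta$ as in Lemma~\ref{lem:disp}. The identity
\[4\mu\,\partial_\mu h_k^\mu=\sqrt{k(k-1)}\,h_{k-2}^\mu-\sqrt{(k+1)(k+2)}\,h_{k+2}^\mu\]
shows that each derivative of the amplitude in $\mu=|\eta|$ costs $O(M^2)$. If $|y-b|\ll TM$, each integration by parts in $\mu$ therefore gains $M/T\le R^{-\eps}$, and the kernel is negligible.

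If $|y-b|\gtrsim TM$, the integral over the directions of $\eta$ is $O(T^{-(d_2-1)/2})$. Integrate in $t$ and substitute $u=[k]\mu$. By \cite[Lemma 10]{MM} we have $\sum_{[k]\le2M}h_k([k]^{-1/2}v)^2\lesssim M^{1/2}$ uniformly in $v\in\R$. Hence the kernel is at most a constant times
\[M^{-d_2}T^{-\frac{d_2-1}2}\int_{J'}T|\hat\beta(T(u-\lambda))|\sum_{[k]\sim M}|h_k^{u/[k]}(x)h_k^{u/[k]}(a)|\,du\lesssim M^{-d_2}T^{-\frac{d_2-1}2}.\]
Interpolation with $\|\Pi\|_{2\to2}\lesssim T$ gives $\|\Pi\|_{p\to q}\lesssim M^{-2d_2\delta}T^{1-(d_2+1)\delta}$, and we conclude by \eqref{eq:B}.
\end{proof}

\section{From linear to bilinear}\label{s:bil}

In this section $d_1=2$ and $q=4$. Far pieces are covered by \eqref{eq:far}, so let $(G,Q)$ be a near piece with $M\ge R^\eps$. Put
\[\Gamma=(R/M)^{1/2}M^{-d_2/4},\qquad\text{so that}\qquad\Gamma|Q|^{1/4}\sim R^{d/4}.\]
Take a smooth dyadic partition of unity in $x$. Each of its members $\beta$ is a bump function adapted either to an annulus $|x|\sim\rho$ with $M^{2/3}<\rho\lesssim M$, or to the disc $|x|\lesssim\rho=M^{2/3}$. It suffices to prove, for each of them, that
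\begin{equation}\label{eq:Cgoal}
\|\beta Gf\|_4\lessapprox\Gamma|Q|^{1/4}\|f\|_4\qquad(\supp f\subseteq Q).
\end{equation}
Let $r=\rho/M$. For the annuli as well as for the disc, Proposition~\ref{prp:cluster} applies (with a larger $A$) with $\Sigma\lesssim r^{-1/2}$. Hence
\begin{equation}\label{eq:lin}
\|\beta G\|_{2\to4}\lessapprox r^{-1/4}\Gamma.
\end{equation}
We may thus assume that $r$ is smaller than any given constant, and we must remove the factor $r^{-1/4}$.

For $r\le\alpha\ll1$ and a unit vector $\theta\in\R^2$, let $B_\theta=\varphi_\theta(D_x)\beta$. Here $\varphi_\theta$ is any bump function adapted to the sector where $|\xi|\sim1$ and $\xi$ makes an angle at most $\alpha$ with $\theta$. Note that $\rho\alpha\ge M^{1/3}$.

\begin{lem}\label{lem:strip}
Let $Y_\theta=\{(x,y):|x\cdot\theta^\perp|\le R^\eps\alpha M\}$. Then $\|B_\theta G\one_{\X\setminus Y_\theta}\|_{2\to4}$ is negligible.
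\end{lem}
\begin{proof}
Assume $\theta=(1,0)$. For each $\eta$, the operator $G$ acts as a function of $H_\mu$ that satisfies \eqref{eq:adm} uniformly. So only times $|t|\le R$ matter in the Fourier inversion formula. We have
\[e^{itH_\mu}x_2e^{-itH_\mu}=\cos(2t\mu)\,x_2+\mu^{-1}\sin(2t\mu)\,D_{x_2}.\]
Moreover $|\mu^{-1}\sin2t\mu|\lesssim M$, because either $\mu\sim1/M$ or $M=R$. Since $\rho\alpha\ge1$, composing $B_\theta^*$ on the left with $j$ factors $x_2$ and $k$ factors $D_{x_2}$, in any order, gives an operator of norm $O(\rho^j\alpha^k)$ on $L^2$. Hence $\|x_2^me^{-itH_\mu}B_\theta^*\|_{2\to2}\lesssim(\alpha M)^m$ for all $m$. This proves the claim from $L^2$ to $L^2$, and Bernstein's inequality completes the proof.
\end{proof}

\begin{lem}\label{lem:bil}
There is a constant $C_1$ such that, if $\alpha=r$, or if the angle between $\theta$ and $\theta'$ lies in $[C_1\alpha,\pi/2]$, then
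\[\|(B_\theta Gf)(B_{\theta'}Gf')\|_2\lessapprox\alpha^{-1/2}\Gamma^2\|f\|_2\|f'\|_2.\]
\end{lem}
\begin{proof}
For $\alpha=r$ this follows from \eqref{eq:lin}. In the other case, fix $\mu\lesssim1/M$ and $\lambda\in J$. With $\psi$ as in the proof of Proposition~\ref{prp:cluster}, consider the positive operator $W=B_\theta\psi(M(\lambda-H_\mu))B_\theta^*$ on $L^2(\R^2)$. We claim that its kernel satisfies $|W(x,a)|\lesssim\alpha/M$, and is negligible, with rapid decay at infinity, unless
\begin{equation}\label{eq:cone}
|(x-a)\cdot\theta^\perp|\le C_2\bigl(\alpha|x-a|+R^\eps/\alpha\bigr),
\end{equation}
where $C_2$ does not depend on $C_1$.

Assume $\theta=(1,0)$. Let $\tilde\varphi$ be a bump function adapted to $\{\xi_1\sim1,\ |\xi_2|\lesssim\alpha\}$ and equal to $1$ within distance $\alpha$ of $\supp\varphi_\theta$. As $\rho\alpha\ge M^{1/3}$, we have $W=B_\theta W_0B_\theta^*$ up to a negligible error, where $W_0=\psi(M(\lambda-H_\mu))\tilde\varphi(D_x)$. Mehler's formula gives
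\[W_0(x,a)=\frac CM\iint\hat\psi(t/M)\,e^{i(t\lambda-\tau\mu^2|x|^2)}\,e^{i\xi\cdot(x/\cos2t\mu-a)-i\tau|\xi|^2}\,\tilde\varphi(\xi)\,\frac{d\xi\,dt}{\cos2t\mu},\]
with $\tau=\tan(2t\mu)/(2\mu)\sim t$. For $|x|\lesssim\rho$, the $\xi$-gradient of the phase is $x-a-2\tau\xi+O(r|t|)$.

If $|t|\gg|x_1-a_1|$, integration by parts in $\xi_1$ bounds the $\xi$-integral by $C_m\alpha(1+|t|)^{-m}$. It follows that
\[|W_0(x,a)|\lesssim\alpha M^{-1}(1+|x_1-a_1|),\]
and that only times $|t|\lesssim|x_1-a_1|+R^\eps$ matter. For these times, integration by parts in $\xi_2$ gives a negligible bound outside a set of the form \eqref{eq:cone}. Now $\varphi_\theta(D_x)$ is the convolution with an $L^1$-normalized Schwartz function adapted to a $1\times\alpha^{-1}$ rectangle. Hence the localization passes to $W$, and $W(x,x)\lesssim\alpha/M$. By positivity, $|W(x,a)|^2\le W(x,x)W(a,a)$, and the claim follows.

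Define $W'$ similarly from $\theta',\mu',\lambda'$. If $C_1\gg C_2$, then the two conditions \eqref{eq:cone} together confine $x-a$ to a rectangle with sides $\lessapprox\alpha^{-2}$ and $\lessapprox\alpha^{-1}$. By Schur's test, the operator with kernel $W(x,a)W'(x,a)$ has norm $\lessapprox\alpha^{-1}M^{-2}$. This operator is $\mathcal T\mathcal T^*$, where
\[\mathcal T(g\otimes g')=\bigl(B_\theta\psi^{1/2}(M(\lambda-H_\mu))g\bigr)\bigl(B_{\theta'}\psi^{1/2}(M(\lambda'-H_{\mu'}))g'\bigr).\]
Therefore $\|B_\theta v\,B_{\theta'}v'\|_2\lessapprox\alpha^{-1/2}M^{-1}\|v\|_2\|v'\|_2$ whenever the $H_\mu$-spectrum of $v$ and the $H_{\mu'}$-spectrum of $v'$ lie in intervals of length $1/M$ meeting $J$.

Put $u=B_\theta Gf$ and $\tilde u=B_{\theta'}Gf'$. Summing over such intervals, by the Cauchy-Schwarz inequality and \eqref{eq:disc}, we obtain
\[\|u^\eta\tilde u^{\eta'}\|_{L^2(\R^2)}\lessapprox\alpha^{-1/2}(R/M)\|f^\eta\|_2\|(f')^{\eta'}\|_2.\]
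Finally, Bernstein's inequality and Plancherel's theorem in $y$ give
\[\|u\tilde u\|_2^2\lesssim M^{-d_2}\int\|u(x,\cdot)\|_2^2\|\tilde u(x,\cdot)\|_2^2\,dx\sim M^{-d_2}\iint\|u^\eta\tilde u^{\eta'}\|_2^2\,d\eta\,d\eta'.\qedhere\]
\end{proof}

\begin{proof}[Proof of \eqref{eq:goal} in case \textup{(C)}]
Let $\varphi\in C_c^\infty(\R^2\setminus\{0\})$ equal $1$ where $|\xi|^2$ lies in a fixed neighbourhood of $J$. Since $r$ is small, $H_\mu-\lambda$ is elliptic on the support of $(1-\varphi(\xi))\beta(x)$ for $\lambda\in J$ and $\mu\lesssim1/M$. If $v$ has $H_\mu$-spectrum within $1/M$ of $\lambda$, the elliptic parametrix, with semiclassical parameter $1/\rho$, gives
\[\|(1-\varphi(D_x))\beta v\|_{W_2^2(\R^2)}\lesssim\|(H_\mu-\lambda)v\|_2+\rho^{-2}\|v\|_2\lesssim M^{-1}\|v\|_2.\]
By \eqref{eq:disc} and the inequalities of Sobolev, Bernstein and Minkowski, it follows that $\|(1-\varphi(D_x))\beta G\|_{2\to4}\lesssim\Gamma$. It remains to estimate $w=\varphi(D_x)\beta Gf$. After a finite splitting, we may assume that $\varphi$ is supported in a narrow sector.

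We use a Whitney decomposition, as in \cite{TVV}. Write $w^2=\sum_\alpha w_\alpha$, where $\alpha=r,2r,4r,\dots$, by inserting smooth cutoffs in the angle between the two frequencies. In $w_r$ this angle is at most $8C_1r$, and in the other terms it lies in $[2C_1\alpha,8C_1\alpha]$. Partition both angular variables smoothly at scale $\alpha$, and separate them in the cutoff by Fourier inversion. This represents $w_\alpha$ as a rapidly convergent superposition of sums
\[\sum_\theta(B_\theta Gf)(B_{\theta'}Gf).\]
Here the directions $\theta$ are $\alpha$-separated, $\theta'$ is obtained from $\theta$ by a fixed rotation of angle $O(\alpha)$, and Lemma~\ref{lem:bil} applies to each pair. The Fourier supports in $x$ of the summands have bounded overlap. So, up to a negligible multiple of $\|f\|_4^4$, Lemmas~\ref{lem:strip} and~\ref{lem:bil} bound the squared $L^2$ norm of such a sum by
\[\lessapprox\alpha^{-1}\Gamma^4\sum_\theta\bigl(\|f\|_{L^2(Y_\theta)}^4+\|f\|_{L^2(Y_{\theta'})}^4\bigr).\]
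Let $n(x)=(\alpha+|x|/M)^{-1}$. On $Q$ we have $\sum_\theta\one_{Y_\theta}\lessapprox n$, while $\int_{Y_\theta\cap Q}n\lessapprox\alpha|Q|$. Therefore
\[\sum_\theta\|f\|_{L^2(Y_\theta)}^4\le\sum_\theta\int_{Y_\theta\cap Q}n\int_{Y_\theta}\frac{|f|^4}n\lessapprox\alpha|Q|\,\|f\|_4^4,\]
and likewise for $\theta'$. There are $O(\log R)$ values of $\alpha$, so \eqref{eq:Cgoal} follows.
\end{proof}

\section{Local smoothing in the plane}\label{s:plane}

Now $d_1=d_2=1$, $q=8/3$ and $\sigma(p)=1/2$. We rely on the following theorem of Gao, Liu, Miao and Xi, which extends that of Guth, Wang and Zhang \cite{GWZ} to variable coefficients.

\begin{thm}[{\cite[Theorem 1.4]{GLMX}}]\label{thm:LS}
Let $\phi(z,\xi)$, where $z\in\R^3$ and $\xi\in\R^2\setminus\{0\}$, be real, smooth and homogeneous of degree $1$ in $\xi$. Let $\mathfrak a$ be a symbol of order $0$, compactly supported in $z$ and supported where $|\xi|\sim\Lambda\ge1$. Suppose that, on the conic support of $\mathfrak a$, the matrix $\partial_{(z_1,z_2)}\partial_\xi\phi$ is invertible and each cone $\xi\mapsto\partial_z\phi(z,\xi)$ has a nonvanishing principal curvature. Then, for $2\le\ell\le4$,
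\[\Bigl\|\int e^{i\phi(z,\xi)}\mathfrak a(z,\xi)\hat f(\xi)\,d\xi\Bigr\|_{L^\ell(\R^3)}\le C_\eps\Lambda^\eps\|f\|_\ell.\]
\end{thm}

The case $\ell<4$ comes from interpolation with the standard $L^2$ bound. The constant is uniform for compact families of phases and bounded families of symbols; see the quantitative conditions in \cite[\S2.2]{GLMX}. If $\phi-z_j\xi_j$ and $\mathfrak a$ are independent of $z_j$, where $j\in\{1,2\}$, then compact support in $z_j$ is not needed. Indeed, the operator then commutes with translations in that variable, and its kernel decays rapidly at large distances.

We first rescale. For a near piece, replace $(x,y)$ by $(Mx,M^2y)$. For a far piece, replace it by $(a+Rx,R|a|y)$. Then $L$ becomes $S^{-2}P^2$, where
\[P=(D_x^2+V(x)D_y^2)^{1/2},\]
and $Q$ is contained in a strip $\Omega$. In the near case $V=x^2$, $\Omega=\{|x|\le A\}$ and $K=P^2/|D_y|$. In the far case $V=(1+Rx/a)^2$ and $\Omega=\{|x|\le3\}$, so that $V\sim1$ near $\Omega$. In both cases
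\[G=F(P^2/S^2)\,\Theta,\qquad\Theta=\varphi(P/S,D_y/S),\]
with $\varphi$ in a bounded subset of $C_c^\infty((0,\infty)\times\R)$. We speak of the \emph{periodic case} when $V=x^2$ and $\varphi$ is supported away from $(0,\infty)\times\{0\}$. This covers all pieces with $M<R$.

Let $N=R/S$, and let $c>0$ be small. Up to a negligible error,
\[G=\int_{|t|\le cN}k(t)e^{itP}\Theta\,dt,\qquad\|k\|_2\lesssim S^{1/2}.\]
By H\"older's inequality in $t$, \eqref{eq:goal} follows once we prove
\begin{equation}\label{eq:Dgoal}
\int_{|t|\le cN}\|e^{itP}\Theta f\|_{L^q(\Omega)}^q\,dt\lessapprox N\|f\|_q^q\qquad(\supp f\subseteq Q).
\end{equation}
Recall that $S\ge R^\eps$, so errors that decay rapidly in $S$ are negligible.

\begin{lem}\label{lem:short}
There is $c>0$ such that, for all $m$ and all $f\in L^2\cap L^q(\R^2)$,
\begin{equation}\label{eq:short1}
\Bigl(\int_{|t|\le c}\|e^{itP}e^{-i\theta K}\Theta f\|_{L^q(\Omega)}^q\,dt\Bigr)^{1/q}\lessapprox\|f\|_q+C_mR^{-m}\|f\|_2.
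\end{equation}
Here $|\theta|\le c$ in the periodic case, and $\theta=0$ otherwise. In the periodic case we also have
\begin{equation}\label{eq:short2}
\Bigl(\int_{|\theta|\le c}\|e^{i\theta K}\Theta f\|_{L^q(\R^2)}^q\,d\theta\Bigr)^{1/q}\lessapprox\|f\|_q+C_mR^{-m}\|f\|_2.
\end{equation}
\end{lem}
\begin{proof}
\emph{The parametrix.} Let $u(t,x,y)=e^{itP}e^{-i\theta K}\Theta f(x,y)$. For $|t|\le4c$ and $x$ in a fixed compact interval,
\begin{equation}\label{eq:param}
u=\iint e^{i(y\eta+\phi(t,\theta,x,\xi,\eta))}\,\mathfrak a(t,\theta,x,\xi,\eta)\,\hat f(\xi,\eta)\,d\xi\,d\eta,
\end{equation}
up to an operator with negligible norm from $L^2$ to every Sobolev space. The symbol $\mathfrak a$ has order $0$ and is supported where $\xi^2+V(x)\eta^2\sim S^2$ and $|\eta|\lesssim S$. The phase is homogeneous, equals $x\xi$ at $t=\theta=0$, and satisfies
\[\partial_t\phi=\bigl((\partial_x\phi)^2+V\eta^2\bigr)^{1/2},\qquad\partial_\theta\phi=-\bigl((\partial_x\phi)^2+V\eta^2\bigr)/|\eta|,\]
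the second equation referring to the periodic case.

This is the usual short-time construction, with $h=1/S$ and with $\omega=h\eta$ as a smooth bounded parameter. Indeed, $C_c^\infty$ functions of $h^2D_x^2+\omega^2V$ are semiclassical pseudodifferential operators \cite[Chapter 8]{DS}. The operator $\Theta$ is such a function, and $hP$ and (in the periodic case) $hK$ agree with such functions on its range. So \cite[Chapter 10]{Z} applies, and the phase is homogeneous because the Hamiltonians are homogeneous near the microsupport of $\Theta$. Outside the periodic case, finite propagation speed in $x$ allows us first to replace $V$, outside a large interval, by a function with all derivatives bounded.

\emph{The nondegenerate estimates.} Take $t=0$ and $z=(x,y,\theta)$. The cones in \eqref{eq:param} are the graphs of $-\xi^2/|\eta|-x^2|\eta|$, which are curved for every $x$. The region of large $|x|$ is negligible in the periodic case, by the exponential decay of Hermite functions beyond their turning points. So Theorem~\ref{thm:LS} gives \eqref{eq:short2}.

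Next fix $\theta$ and take $z=(x,y,t)$. The cones are the graphs of $(\xi^2+V(x)\eta^2)^{1/2}$, which are curved where $V(x)\ne0$. This proves \eqref{eq:short1} for far pieces. For near pieces it leaves the region $|x|\le r_0$, where we may take $r_0\ll c$.

\emph{Evolution in $x$.} The function $u$ solves $(\partial_t^2+P^2)u=0$, and its Fourier transform in $(t,y)$ is supported in $S\cdot\supp\varphi$. For $(\tau,\eta)$ near this set and $|x|\le2r_0$, the equation $v''+(\tau^2-x^2\eta^2)v=0$ has no turning points. Its WKB solutions express $u(\cdot,x,\cdot)$ as a sum of four terms
\[\mathcal U_xg=e^{\pm i\Phi(x,D_t,D_y)}\,\mathfrak b(x,D_t,D_y)g,\qquad\Phi(x,\tau,\eta)=\int_0^x\sqrt{\tau^2-w^2\eta^2}\,dw.\]
Here $g$ is $u|_{x=0}$ or $S^{-1}\partial_xu|_{x=0}$, and $\mathfrak b$ is a symbol of order $0$ supported where $\tau\sim S$ and $|\eta|\lesssim S$.

Since $r_0\ll c$, the convolution kernel of $\mathcal U_x$ is negligible and rapidly decreasing where $|t|+|y|\ge c$. Also $\|g(t,\cdot)\|_2\lesssim S^C\|f\|_2$ for all $t$. Hence we may cut $g$ off smoothly to $|t|\le4c$ and replace it by the expression obtained from \eqref{eq:param}. This has phase $y\eta+\phi(t,\theta,0,\xi,\eta)$. At $x=0$ we have $|\xi|\sim S$ and $\partial_t\partial_\xi\phi=\operatorname{sgn}\xi+O(c)$. So $f\mapsto g$ is a nondegenerate Fourier integral operator of order $0$, and $\|g\|_2\lesssim\|f\|_2$.

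Let $E_\nu=e^{i\nu D_y^2/D_t}$, composed with a smooth frequency cutoff to $\tau\sim S$, $|\eta|\lesssim S$ that equals $1$ on the support of $\mathfrak b$. For $0\le\nu\le r_0^3$, geometric optics writes $E_\nu g$ as an oscillatory integral of the same form as $g$, up to an operator with a negligible, rapidly decreasing kernel. Its phase satisfies $\partial_\nu\phi=\eta^2/\partial_t\phi$. With $z=(t,y,\nu)$ the cone is the graph of $\eta^2/\tau$, so Theorem~\ref{thm:LS} gives
\begin{equation}\label{eq:aux}
\int_0^{r_0^3}\|E_\nu g\|_4^4\,d\nu\lessapprox\|f\|_4^4.
\end{equation}

\emph{The dyadic strips.} Cover $[-r_0,r_0]$ by the interval $I_r=[-r,r]$ with $r=S^{-1/3}$ and by $O(\log S)$ sets $I_r=\{r/2\le|x|\le r\}$ with $S^{-1/3}<r\le r_0$. We claim that
\begin{equation}\label{eq:strip}
\int_{I_r}\|\mathcal U_xg\|_4^4\,dx\lessapprox r\,\|E_\nu g\|_4^4\qquad(0\le\nu\le r^3).
\end{equation}
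The function $\mathcal U_xg$ is obtained from $E_\nu g$ by the multiplier $e^{i(\pm\Phi-\nu\eta^2/\tau)}\mathfrak b$. A translation in $t$ allows us to replace $\Phi$ by $\Phi-x\tau$. Put $x=rx'$ and $\nu=r^3\nu'$, and dilate $(t,y)$ by $r^3$. The frequencies now have size $\Lambda=r^3S$, and the phase is
\[t\tau+y\eta\mp\int_0^{x'}\frac{w^2\eta^2\,dw}{\tau+\sqrt{\tau^2-r^2w^2\eta^2}}-\nu'\frac{\eta^2}\tau.\]
It depends smoothly on $(r,\nu')\in[0,r_0]\times[0,1]$. If $r=S^{-1/3}$, then $\Lambda=1$, the multipliers are bounded in $C_c^\infty$, and \eqref{eq:strip} is immediate. Otherwise $|x'|\sim1$, and the derivative $\partial_\eta^2\partial_{x'}$ of the phase is
\[\mp x'^2\tau^2(\tau^2-r^2x'^2\eta^2)^{-3/2}.\]
So the cones are curved, uniformly down to $r=0$, and Theorem~\ref{thm:LS} with $z=(t,y,x')$ gives \eqref{eq:strip}.

Average \eqref{eq:strip} over $\nu\in[0,r^3]$ and use \eqref{eq:aux}. Together with Plancherel's theorem, this yields
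\[\|\mathcal U_xg\|_{L^4(I_r\times\R^2)}\lessapprox r^{-1/2}\|f\|_4,\qquad\|\mathcal U_xg\|_{L^2(I_r\times\R^2)}\lesssim r^{1/2}\|f\|_2.\]
Since $3/8$ is the mean of $1/4$ and $1/2$, the powers of $r$ cancel when we interpolate to $L^{8/3}$. Summing over $r$ proves \eqref{eq:short1}.
\end{proof}

\begin{proof}[Proof of \eqref{eq:goal} in case \textup{(D)}]
If $N=1$, then \eqref{eq:Dgoal} is \eqref{eq:short1}. So assume that we are in the periodic case, and put $v=\Theta f$. We shall also use Lemma~\ref{lem:short} with a larger cutoff $\Theta'$ such that $\Theta'\Theta=\Theta$. Its error terms can be omitted, because the propagators are unitary and $\|f\|_2\lesssim R^C\|f\|_q$.

Apply \eqref{eq:short1} to $e^{it_0P}e^{i\theta K}v$, and integrate over $|t_0|\le N$ and $|\theta|\le c$. This gives
\begin{equation}\label{eq:step1}
\int_{|t|\le cN}\|e^{itP}v\|_{L^q(\Omega)}^q\,dt\lessapprox\int_{|t|\le N}\int_{-\pi}^\pi\|e^{itP}e^{i\theta K}v\|_q^q\,d\theta\,dt.
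\end{equation}

For fixed $x$, the function $w(\theta,y)=e^{i\theta K}v(x,y)$ is $2\pi$-periodic in $\theta$, because $K$ has integer spectrum. Its frequencies $(k,\eta)$ satisfy $k\sim|\eta|\sim S$. Since $P^2=K|D_y|$, the operator $e^{itP}$ acts on $w$ as the Fourier multiplier $e^{it\sqrt{k|\eta|}}$. Theorem~\ref{thm:LS}, after a dilation by $N$ and with $\Lambda=NS=R$, shows that
\[\int_{|t|\le N}\|e^{it\sqrt{D_\theta|D_y|}}g\|_{L^q(\R^2)}^q\,dt\lessapprox N\|g\|_{L^q(\R^2)}^q\]
for functions $g$ with such frequencies. As in de Leeuw's transference theorem, we take $g=w(\theta,y)\psi(\theta/n)$, with $\hat\psi\in C_c^\infty$, divide by $n$, and let $n\to\infty$. This gives the same inequality for $w$ on $[-\pi,\pi]\times\R$. Integrating in $x$, we find that the right-hand side of \eqref{eq:step1} is
\[\lessapprox N\int_{-\pi}^\pi\|e^{i\theta K}v\|_q^q\,d\theta.\]

Finally, let $X_j=\int_{|\theta|\le jc/2}\|e^{i\theta K}v\|_q^q\,d\theta$. By \eqref{eq:short2}, $X_2\lessapprox\|f\|_q^q$. Applying \eqref{eq:short2} to $e^{i\theta_0K}v$ and integrating over $|\theta_0|\le jc/2$ gives $X_{j+1}\lessapprox X_j$. A number of steps that depends only on $c$ reaches $[-\pi,\pi]$, and \eqref{eq:Dgoal} follows.
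\end{proof}

This completes the proof of Proposition~\ref{prp:main}.

\section{The multiplier theorems}\label{s:final}

If $H$ is a Schwartz function, then $\|H(\sqrt L)\|_{p\to p}$ is bounded by a Schwartz seminorm of $H$, for $1\le p\le\infty$. To see this, subtract $H(0)e^{-L}$, decompose the rest dyadically, and use \eqref{eq:MM1} together with the dilations $(x,y)\mapsto(tx,t^2y)$.

\begin{proof}[Proof of Theorem~\ref{thm:br}]
By dilation we may take $t=1$. On $[0,\infty)$, the function $(1-\lambda)_+^\kappa$ is the sum of a smooth compactly supported function and a function supported in $[1/2,1]$ that belongs to $W_2^s$ for all $s<\kappa+1/2$. The remark above applies to the first, and Proposition~\ref{prp:main} to the second.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mult}]
We may assume $1<p<2$ and $\|F\|_{MW_2^s}=1$. For $i,j\in\Z$, put $F_i(\tau)=F(4^i\tau^2)\chi(|\tau|)$ and $F_{i,j}=\chi(2^{-j}|D_\tau|)F_i$. We use the Calder\'on-Zygmund criterion of \cite[Proposition I.22]{COSY}, in the form of \cite[Proposition 4.1]{N} with $p_0=1$. Its structural hypotheses follow from doubling, finite propagation speed and the Gaussian heat kernel bounds for $L$ (see \cite{MS}). After dilation, the criterion says that the desired estimate holds if $s>1/2$ and
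\[\sup_i\|F_{i,j}(\sqrt L)\|_{p\to p}\le\alpha_j\quad(j\in\Z),\qquad\sum_{j\ge1}j\alpha_j<\infty.\]

For $j\le0$, the remark above and a dilation give $\alpha_j\lesssim1$. For $j\ge1$, split $F_{i,j}$ by an even cutoff in $C_c^\infty(\R\setminus\{0\})$ that equals $1$ on $[1/4,4]$. Choose $\sigma(p)<s'<s$. By Proposition~\ref{prp:main}, the compactly supported part contributes $O(2^{-j(s-s')})$. All Schwartz seminorms of the other part are $O(2^{-j})$. So the criterion is satisfied.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nec}]
By duality we may assume $p\le2$. Since $\|F(L)\|_{2\to2}\le\|F(L)\|_{p\to p}$, the multiplier estimate forces $s\ge1/2$. For the other two terms of $\sigma(p)$, we test on a wave packet that crosses $\{x=0\}$.

Fix nonzero functions $g_1\in C_c^\infty(\R^{d_1})$ and $g_2$ with $\hat g_2\in C_c^\infty(\R^{d_2})$, and take $\zeta\in C_c^\infty(\R^{d_2})$ equal to $1$ on $\supp\hat g_2$. Let $c$ be given by Lemma~\ref{lem:disp} for $J=[1/2,3/2]$. For large $M$, set $R=cM$. For $1\ll\rho\le R^{2/3}$, define
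\[f(x,y)=e^{ix_1}g_1\Bigl(\frac{x_1}\rho,\frac{x_2}{\sqrt\rho},\dots,\frac{x_{d_1}}{\sqrt\rho}\Bigr)\,g_2\Bigl(\frac yM\Bigr),\qquad v=\rho^{(d_1+1)/2}R^{d_2}.\]
Then $\|f\|_\ell\sim v^{1/\ell}$ for all $\ell$. Since $\rho^2/R^2\le1/\rho$, we also have $\|(L-1)f\|_2\le C_0\rho^{-1}\|f\|_2$. So at least three quarters of the spectral mass of $f$ lie within $2C_0/\rho$ of $1$.

Fix a nonzero Schwartz function $\psi$ with $\supp\hat\psi\subseteq[1/2,2]$, and put $F_\lambda=\psi(R(\lambda-\cdot))$. By the spectral theorem,
\[\int_{|\lambda-1|\le3C_0/\rho}\|F_\lambda(L)f\|_2^2\,d\lambda\gtrsim v/R.\]
Hence there is $\lambda\in J$ for which $u=F_\lambda(L)f$ satisfies $\|u\|_2^2\gtrsim\rho v/R$. On the other hand, Lemma~\ref{lem:disp} with $T=R$ gives
\[\|u\|_\infty\lesssim R^{-(d_1+1+3d_2)/2}\,v.\]
Since $\|u\|_p\ge\|u\|_2^{1+2\delta}\|u\|_\infty^{-2\delta}$ and $\|f\|_p\sim v^{1/2+\delta}$, we conclude that
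\[\|F_\lambda(L)\|_{p\to p}\gtrsim(\rho/R)^{1/2-d_1\delta}R^{d_2\delta}.\]
When $\rho$ is a large constant, the right-hand side is comparable to $R^{d\delta-1/2}$. When $\rho=R^{2/3}$, it equals $R^{(d_1/3+d_2)\delta-1/6}$.

As $\|F_\lambda\|_{MW_2^s}\lesssim R^{s-1/2}$, the condition $s\ge\sigma(p)$ is necessary. For the Bochner-Riesz means, Weyl's fractional integration formula gives
\[F_\lambda(L)=R^{\kappa+1}\int_0^\infty\psi_\kappa(R(\lambda-t))\,t^\kappa\,(1-L/t)_+^\kappa\,dt.\]
Here $\psi_\kappa$ is a constant multiple of a fractional derivative of $\psi$ of order $\kappa+1$, and it is a Schwartz function because $0\notin\supp\hat\psi$. Uniform boundedness of the means therefore implies $\|F_\lambda(L)\|_{p\to p}\lesssim R^\kappa$, and hence $\kappa\ge\sigma(p)-1/2$.
\end{proof}

\end{document}
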